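\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calS}{\mathcal{S}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\supp}{supp}
\newcommand{\exampleEnd}{\hfill$\triangle$}

\title{Stable Sets and Localized Cores of Coalitional Games:\\ The Existence Problem Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a coalitional game has a von Neumann--Morgenstern stable set. This settles a question raised by Deng and Papadimitriou in 1994. The problem is $\Sigma^1_1$-complete already for totally balanced games with a fixed number of players, and the games with that many players which have a stable set form a non-Borel set. The proof localizes the core constraints to the faces of a cube of payoff vectors. It leads to a representation theorem: the kernels of any digraph defined by strict linear inequalities between finitely many cubes correspond bijectively to the stable sets of a game. We illustrate the theorem by games with a prescribed number of stable sets and by a game whose only stable set is not semialgebraic.
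\end{abstract}

\section{Introduction}

The stable set is the original solution concept of von Neumann and Morgenstern \cite{vNM} for coalitional games with transferable utility. Its existence is known for several classes of games. For instance, the core of a supermodular game is stable \cite{Shapley71}. Stable sets can be very irregular \cite{Shapley59}, and they need not exist. Lucas \cite{Lucas69} found a ten-player game without a stable set, and Lucas and Rabie \cite{LucasRabie} gave examples in which the core is empty as well.

These examples do not tell us how to recognize the games that have a stable set. Nonemptiness of the core is a linear feasibility problem. Stability of the core is a first-order statement about the reals, for which there is also an explicit finite test \cite{GS}. The existence of a stable set involves a quantifier over \emph{sets} of payoff vectors. Deng and Papadimitriou \cite{DP} pointed out that it might not be decidable, and to our knowledge the question has remained open since.

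Our approach resembles a construction of Adam and Kroupa \cite{AK}. They compute the limiting superdifferential of the Lov\'asz extension by localization. Along a chain of coalitions the game is replaced by its marginal games, and the union of the cores of these localized games is a non-convex polyhedral solution. We use a similar localization for domination. The faces of a cube of payoff vectors take the place of chains, and on each face a core constraint is replaced by its marginal version. By choosing which marginal constraints belong to the game, we can prescribe the non-convex region in which the choice of a stable set is made. Two questions then arise:
\begin{itemize}
\item Which domination relations can occur in such a region?
\item How hard is it to decide whether they admit a stable set?
\end{itemize}

Theorem~\ref{thm:rep} shows that every relation given by strict linear inequalities between finitely many distinct cubes occurs. In Theorem~\ref{thm:main} we deduce that there is a number $n$ such that, among totally balanced $n$-player games,
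\begin{itemize}
\item the existence of a stable set is $\Sigma^1_1$-complete, and hence undecidable,
\item the games with a stable set do not form a Borel set,
\item some game with rational worths has a stable set, but the rational points of none of its stable sets form a computable, or even hyperarithmetical, set.
\end{itemize}
The construction owes much to the example of Lucas. We describe what is taken from it in Subsection~\ref{sub:relation}.

The paper is organized as follows. Section~\ref{sec:prelim} recalls domination and two standard reductions. Section~\ref{sec:cube} introduces games on the cube and their localization, and states the representation theorem. The existence problem is classified in Section~\ref{sec:exist}, and Table~\ref{tab} compares it with the corresponding problems for the core. Section~\ref{sec:ex} contains two families of examples and Section~\ref{sec:concl} lists open questions. Appendix~\ref{app:logic} collects the facts from computability theory, and Appendix~\ref{app:proof} proves Theorem~\ref{thm:rep}.

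\section{Core and Stable Sets}\label{sec:prelim}

Let $N$ be a set of $n$ players. A \emph{game} is a function $v\colon 2^N\to\R$ with $v(\emptyset)=0$. It is \emph{rational} if all its values are rational, and it is then presented to an algorithm by the list of these values. For a vector $x$ and a set $S$ of its coordinates we write $x(S)=\sum_{i\in S}x_i$. The set of nonzero coordinates of $x$ is $\supp x$, and $\chi_S$ is the incidence vector of $S$. We put $\N=\{0,1,\dots\}$. The set of \emph{imputations} and the \emph{core} are
\begin{align*}
\calI(v)&=\{x\in\R^N\mid x(N)=v(N),\ x_i\ge v(\{i\})\text{ for all }i\in N\},\\
\calC(v)&=\{x\in\calI(v)\mid x(S)\ge v(S)\text{ for all }S\subseteq N\}.
\end{align*}
An imputation $x$ \emph{dominates} an imputation $y$ via a nonempty coalition $S$ if
\[
x(S)\le v(S)\qquad\text{and}\qquad x_i>y_i\quad\text{for all }i\in S.
\]
We write $x\succ y$ if this holds for some $S$. In that case $y(S)<v(S)$, so no point of the core is dominated.

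A \emph{digraph} is a set $Y$ with a binary relation $\succ$, also called domination. Subsets of $Y$ carry the induced relation. For $U\subseteq Y$, let $\Dom U$ be the set of points dominated by some point of $U$. A \emph{kernel} of $Y$ is a set $K$ with
\[
K=Y\setminus\Dom K.
\]
The word is used only in this graph-theoretic sense. A \emph{stable set} of $v$ is a kernel of $\calI(v)$.

\begin{lemma}\label{lem:reduce}
Let $Y$ be a digraph.
\begin{enumerate}
\item If no point of $U\subseteq Y$ is dominated, then $Y$ and $Y\setminus\Dom U$ have the same kernels.
\item If $W\subseteq Y$ contains every point that dominates some point of $Y$, then $K\mapsto K\cap W$ is a bijection from the kernels of $Y$ onto the kernels of $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first statement, every kernel of either digraph contains $U$. It therefore avoids $\Dom U$ and dominates every point of that set, which gives the claim. In the second statement, $\Dom K=\Dom(K\cap W)$ for all $K\subseteq Y$. Hence a kernel of $Y$ restricts to a kernel of $W$, and the inverse mapping is $L\mapsto Y\setminus\Dom L$.
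\end{proof}

A game is \emph{totally balanced} if its restriction to each nonempty coalition has a nonempty core. Such games are superadditive. The \emph{cover} of a game $w$ is the game
\[
v(S)=\max\Bigl\{\sum_{\emptyset\ne T\subseteq S}\mu_Tw(T)\Bigm| \mu_T\ge0,\ \sum_{\emptyset\ne T\subseteq S}\mu_T\chi_T=\chi_S\Bigr\}.
\]
It is totally balanced \cite{SS}, depends continuously on $w$, and is computed by linear programming. The next observation goes back to Shapley and Shubik \cite{SS}.

\begin{lemma}\label{lem:cover}
If $\calC(w)\ne\emptyset$, then $w$ and its cover $v$ have the same imputations and the same domination relation.
\end{lemma}
\begin{proof}
We have $v\ge w$, with equality on singletons. Evaluating a core vector of $w$ on $\sum\mu_T\chi_T=\chi_N$ gives $v(N)=w(N)$. Suppose that $x$ dominates $y$ via $S$ in $v$, and let the weights $\mu_T$ attain $v(S)$. Then $\sum\mu_Tx(T)\le\sum\mu_Tw(T)$. So $x(T)\le w(T)$ for some nonempty $T\subseteq S$, and $x$ dominates $y$ via $T$ in $w$. The converse follows from $v\ge w$.
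\end{proof}

\section{Games on the Cube}\label{sec:cube}

This section has three parts. First we replace coalitions by arbitrary linear inequalities. Then we localize the inequalities to faces. The last part states the representation theorem.

\subsection{Definition and basic properties}

Let $B=[0,1]^d$ and $\Delta=\{x\in B\mid x_1+\dots+x_d\le1\}$.

\begin{definition}\label{def:system}
A \emph{cube system} is a finite family of inequalities $\ell\cdot x\le\beta$, where $\ell\in\Q^d\setminus\{0\}$ and $\beta\in\R$, all of which hold on $\Delta$. A point $x\in B$ \emph{dominates} $y\in B$ through such an inequality if
\begin{equation}\label{eq:dom}
\ell\cdot x\ge\beta\qquad\text{and}\qquad \ell_i(y_i-x_i)>0\quad\text{for all }i\in\supp\ell.
\end{equation}
We write $x\succ y$ if this happens for some inequality of the system.
\end{definition}

We will often use three consequences of \eqref{eq:dom}. The dominated point $y$ violates the inequality. If $\ell_i>0$, then $y_i>0$. If $\ell_i<0$, then $x_i>0$.

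\begin{proposition}\label{prop:game}
For every cube system there are a totally balanced game $v$ and an injective affine mapping $\iota\colon B\to\calI(v)$ such that the stable sets of $v$ are exactly the images of the kernels of $B$. The player set and $\iota$ depend only on the vectors $\ell$. The game depends continuously on the numbers $\beta$, and it is rational and computable from the system when these numbers are rational.
\end{proposition}
\begin{proof}
Multiply the inequalities by positive integers so that all vectors $\ell$ are integral, and choose an integer $M\ge1$ bounding all $|\ell_i|$. For each coordinate $i$ introduce a block of $M$ \emph{left} and $M$ \emph{right} players. The vector $\iota(x)$ pays $x_i$ to each left player and $1-x_i$ to each right player of block $i$.

Let $S_\ell$ consist of the first $|\ell_i|$ left players of every block with $\ell_i<0$ and the first $\ell_i$ right players of every block with $\ell_i>0$. This coalition determines $\ell$. With $\ell^+=\sum_i\max\{\ell_i,0\}$ we have
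\begin{equation}\label{eq:payoff}
\iota(x)(S_\ell)=\ell^+-\ell\cdot x.
\end{equation}
A \emph{pair} is a coalition of one left and one right player from the same block. Define a game $w$ as follows. Put $w(N)=dM$ and give every pair the worth $1$. Let $w(S_\ell)$ be the largest of $0$ and the numbers $\ell^+-\beta$, taken over the inequalities of the system with left-hand side $\ell$. All other coalitions have worth $0$. No $S_\ell$ contains a pair, so these definitions do not conflict.

Since the inequalities hold on $\Delta$, formula \eqref{eq:payoff} gives $\iota(\Delta)\subseteq\calC(w)$. Every player receives $0$ at some point of $\iota(\Delta)$. Hence all singletons have worth $0$, and the imputations are the nonnegative vectors with sum $dM$.

Suppose that an imputation $y$ pays at least $1$ to every pair. Each pair belongs to a partition of $N$ into $dM$ pairs, so each pair receives exactly $1$. It follows that $y\in\iota(B)$. Thus, if $y\notin\iota(B)$, there are a left player $a$ and a right player $b$ in some block $i$ with $y_a+y_b<1$. Choose $s$ with $y_a<s<1-y_b$. Then $\iota(s\chi_{\{i\}})\in\iota(\Delta)$ dominates $y$ via $\{a,b\}$. Applying Lemma~\ref{lem:reduce}(1) with $U=\iota(\Delta)$ to both $\calI(w)$ and $\iota(B)$, we see that these two digraphs have the same kernels.

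Within $\iota(B)$ there is no domination via $N$, via a pair, or via a coalition of worth $0$. By \eqref{eq:payoff}, domination via the coalitions $S_\ell$ is precisely the relation of Definition~\ref{def:system}. Let $v$ be the cover of $w$ and apply Lemma~\ref{lem:cover}. The remaining assertions are visible from the construction.
\end{proof}

\begin{remark}
The pairs of one block generate a glove game with equally many left and right gloves, whose core is a segment. The cube $\iota(B)$ is the product of these segments. In the terminology of \cite{AK}, it is the core of the marginal game obtained from the sum of the $d$ glove games and a chain that adds one block at a time.\exampleEnd
\end{remark}

\subsection{Localization by marginal inequalities}

Consider an inequality $\ell\cdot x\le\beta$. A coordinate $i\in\supp\ell$ is \emph{saturated} at $y\in B$ if $\ell_iy_i=\min\{\ell_i,0\}$. This means that the members of $S_\ell$ in block $i$ receive $1$, the largest payoff available in the cube. For $J\subseteq\supp\ell$, let $\ell_J$ agree with $\ell$ on $J$ and vanish elsewhere. The \emph{marginal inequality} on $J$ is
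\begin{equation}\label{eq:marginal}
\ell_J\cdot x\le\beta_J,\qquad\text{where}\quad\beta_J=\beta-\sum_{i\notin J}\min\{\ell_i,0\}\ge\beta.
\end{equation}
For integral $\ell$ it has a simple meaning. The members of $S_\ell$ outside the blocks of $J$ are served first and receive $1$ each. The other members then claim what remains of $\ell^+-\beta$.

\begin{lemma}\label{lem:local}
Let $\beta\ge0$ and $y\in B$.
\begin{enumerate}
\item If $\ell\cdot y\le\beta$, then $y$ satisfies all marginal inequalities.
\item Let $\ell\cdot y>\beta$, and let $J$ be the set of coordinates in $\supp\ell$ that are not saturated at $y$. Then $J\ne\emptyset$, and there is $x\in B$ with $\ell_J\cdot x>\beta_J$ and $\ell_i(y_i-x_i)>0$ for all $i\in J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\ell_iy_i\ge\min\{\ell_i,0\}$, we have $\ell_J\cdot y-\beta_J\le\ell\cdot y-\beta$ for every $J$. This proves the first statement. For the set $J$ in the second statement equality holds, so $\ell_J\cdot y>\beta_J\ge0$ and $J\ne\emptyset$. Every coordinate $i\in J$ can be moved within $[0,1]$ so as to decrease $\ell_iy_i$. A sufficiently small move gives $x$.
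\end{proof}

Consequently, $y$ is dominated through an inequality if and only if it violates the inequality and none of its coordinates is saturated. For a face $F$ of $B$, define the \emph{localized core} $\calC_F$ as the set of $y\in F$ satisfying those inequalities of the system that have no coordinate saturated on all of $F$. Then
\begin{equation}\label{eq:union}
B\setminus\Dom B=\bigcup_F\calC_F.
\end{equation}
Indeed, an inequality violated by a point of $\calC_F$ has a saturated coordinate there, and an undominated point lies in $\calC_F$ for the smallest face $F$ containing it. Formula \eqref{eq:union} is our counterpart of the decomposition of the intermediate set into cores of marginal games \cite[Theorem~2]{AK}. The face $F=B$ gives the ordinary core. The other terms can be changed without changing the core, by adding marginal inequalities to the system.

\begin{example}\label{ex:faces}
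Let $d=3$ and take the single inequality $x_1+x_2+x_3\le1$. A point outside $\Delta$ with three positive coordinates is dominated by a multiple of itself lying in $\Delta$. No other point is dominated. The unique kernel is therefore the non-convex union of $\Delta$ and the three faces $x_i=0$. Adding the marginal inequality $x_1+x_2\le1$ removes from the kernel the part of the face $x_3=0$ outside $\Delta$, and changes nothing else.\exampleEnd
\end{example}

\subsection{Representation of polyhedral digraphs}

\begin{definition}\label{def:poly}
A \emph{polyhedral digraph} has a vertex set $V=A\times[0,1]^k$, where $A$ is a nonempty finite set of \emph{states}, and is given by finitely many \emph{rules}. A rule $r$ consists of two distinct states $a(r),b(r)$ and affine mappings $\varphi_r,\psi_r\colon\R^k\to\R^m$ with rational linear parts, where $m\ge1$. We put $(a,p)\succ(b,q)$ if, for some rule $r$,
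\[
a=a(r),\qquad b=b(r),\qquad \varphi_{r,i}(p)>\psi_{r,i}(q)\quad\text{for }i=1,\dots,m.
\]
\end{definition}

Inequalities may be repeated, so the common value of $m$ is no restriction. Any finite disjunction of finite conjunctions of strict linear inequalities in $(p,q)$, with rational coefficients of the variables, can thus serve as the condition for domination from one state to another.

\begin{theorem}\label{thm:rep}
For every polyhedral digraph $V$ there are a totally balanced game $v$ and an injective mapping $\kappa\colon V\to\calI(v)$, affine on each cube $\{a\}\times[0,1]^k$, such that $K\mapsto\kappa^{-1}(K)$ is a bijection from the stable sets of $v$ onto the kernels of $V$.

Moreover, suppose that the digraphs $V_t$, $t\in[0,1]$, differ only in the constant terms of their rules, and that these terms are affine functions of $t$ with rational coefficients. Then the games $v_t$ can be chosen with a common player set and continuous in $t$. For rational $t$, both $v_t$ and $\kappa_t$ are rational and computable from $t$.
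\end{theorem}
\begin{proof}
The proof is given in Appendix~\ref{app:proof}.
\end{proof}

The construction uses localization twice. First we omit some marginal inequalities, as in Example~\ref{ex:faces}, so that the core leaves a prescribed union of faces undominated. Some of these faces then belong to every stable set. Next we let them enforce further inequalities on the remaining faces, this time including all marginal inequalities. After these two rounds, only copies of the vertices of $V$ can still dominate anything that remains.

\section{Existence of Stable Sets}\label{sec:exist}

In this section we encode computations in a polyhedral digraph and derive the main result. We then compare the construction with earlier work.

\subsection{Simulation of counter programs}

A \emph{program} has $k\ge2$ counters and finitely many labels, one of which is the initial label $\lambda_0$. A \emph{configuration} is a pair $(\lambda,c)$ consisting of a label and a vector $c\in\N^k$. There are finitely many \emph{transitions}. Each of them specifies two labels $\lambda,\lambda'$ and a conjunction of conditions of the forms
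\begin{equation}\label{eq:trans}
c_i'=c_i+\delta\quad(\delta\in\{-1,0,1\}),\qquad c_i=0.
\end{equation}
If these conditions hold, then $(\lambda',c')$ is a \emph{successor} of $(\lambda,c)$. A counter $c_i'$ that is not mentioned may take any value, so a program can guess a natural number.

A program also has access to an \emph{oracle} $\xi\in\{0,1\}^\N$. A label may carry one of the two tests $\xi_{c_1}=0$ and $\xi_{c_1}=1$. A configuration is \emph{legal} unless it fails the test of its label. An \emph{infinite run} is an infinite sequence of legal configurations that starts at $(\lambda_0,0)$ and in which each term is followed by a successor. We encode $\xi$ by the number
\[
t(\xi)=\sum_{\nu\ge0}2\xi_\nu3^{-\nu-1}\in[0,1].
\]

\begin{proposition}\label{prop:sim}
For every program there is a family $V_t$ as in Theorem~\ref{thm:rep} such that $V_{t(\xi)}$ has a kernel if and only if the program has an infinite run with oracle $\xi$. An infinite run is computable from the set of rational points of any kernel.
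\end{proposition}
\begin{proof}
Write $s\approx s'$ if $2s<3s'$ and $2s'<3s$. This forces both numbers to be positive, and for integral powers of $2$ it means equality. Put $\tau(s)=3s$ for $s<1/2$ and $\tau(s)=3s-2$ for $s>1/2$. A condition involving $\tau(1/2)$ is regarded as false.

The states are $U,X,X',O,Z_1,Z_2,Z_3$, together with $P_\lambda,Q_\lambda,E_\lambda$ for each label $\lambda$. In the list below, $a\to b$ is followed by a condition under which $(a,p)\succ(b,q)$.
\begin{enumerate}
\item $U\to X$ and $U\to X'$: \ $q_1\approx1$ and $q_2\ne t$.
\item $X\to X'$ and $X'\to X$: \ $p_1/2<q_1<p_1$.
\item $X\to X'$ and $X'\to X$: \ $q_1\approx p_1/2$ and $q_2\ne\tau(p_2)$.
\item $X\to P_\lambda$, $X\to Q_\lambda$ and $X\to E_\lambda$: \ $p_1/2<q_i<p_1$ for some $i$.
\item $X\to P_\lambda$, if $\lambda$ carries the test $\xi_{c_1}=1$: \ $p_1\approx q_1$ and $p_2<1/2$. For the test $\xi_{c_1}=0$ we use $p_2>1/2$ instead.
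\item $P_\lambda\to Q_\lambda$, $Q_\lambda\to P_\lambda$ and $Q_\lambda\to E_\lambda$: \ $p_i\approx q_i$ for all $i$.
\item $P_{\lambda'}\to E_\lambda$, for each transition from $\lambda$ to $\lambda'$: \ all $p_i$ are positive, and the conditions \eqref{eq:trans} of the transition hold in the forms $p_i\approx2^{-\delta}q_i$ and $q_i\approx1$, respectively.
\item $E_\lambda\to O$: \ all $p_i$ are positive. \quad $Q_{\lambda_0}\to O$: \ $p_i\approx1$ for all $i$.
\item $O\to Z_1$, $Z_1\to Z_2$, $Z_2\to Z_3$ and $Z_3\to Z_1$: \ always.
\end{enumerate}
Each condition is a finite disjunction of conjunctions of strict linear inequalities, and $t$ occurs only as a constant term. Fix $t=t(\xi)$ and put $w_\nu=\sum_{i\ge0}2\xi_{\nu+i}3^{-i-1}$. Then $w_0=t$ and $w_{\nu+1}=\tau(w_\nu)$. Also $w_\nu\le1/3$ if $\xi_\nu=0$, and $w_\nu\ge2/3$ if $\xi_\nu=1$.

\emph{The states $U,X,X'$.} These states receive no domination from the others. We claim that they have a unique kernel $L$. It consists of all points of $U$ and of those points of $X$ and $X'$ for which $p_1=0$ or $(p_1,p_2)=(2^{-\nu},w_\nu)$ for some $\nu$.

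The points of $U$, and the points of $X,X'$ with first coordinate $0$, are undominated. Rules 2 and 3 only allow $p_1>q_1$. Hence a point with first coordinate $1$ is in a kernel exactly when its second coordinate is $t$. Suppose that the claim holds for first coordinates at least $2^{-\nu}$. Rule 2 excludes all points with $2^{-\nu-1}<q_1<2^{-\nu}$. A point with $q_1=2^{-\nu-1}$ is then dominated by the kernel only through rule 3, and this happens exactly when $q_2\ne w_{\nu+1}$. Induction proves uniqueness, and the same calculation shows that $L$ is a kernel.

For a configuration $\gamma=(\lambda,c)$, let $P(\gamma)$, $Q(\gamma)$ and $E(\gamma)$ denote the points of $P_\lambda$, $Q_\lambda$ and $E_\lambda$ with coordinates $(2^{-c_1},\dots,2^{-c_k})$. By rule 4, the set $L$ dominates all other points of these states whose coordinates are all positive. Among the points $P(\gamma),Q(\gamma),E(\gamma)$ it dominates exactly the points $P(\gamma)$ with $\gamma$ illegal. Points of $P_\lambda,Q_\lambda,E_\lambda$ with a zero coordinate dominate nothing.

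\emph{From a kernel to a run.} Let $K$ be a kernel of $V_t$. Its part in $U,X,X'$ is $L$. Each of the states $O,Z_1,Z_2,Z_3$ lies entirely inside or entirely outside $K$. If $O$ were outside, each $Z_i$ would be inside exactly when its predecessor on the cycle is outside. This is impossible on a cycle of length three, so $O$ is inside. By rule 8, $K$ contains neither $Q(\lambda_0,0)$ nor any $E(\gamma)$.

Let $\calS=\{\gamma\mid P(\gamma)\in K\}$. All members of $\calS$ are legal. By rule 6, $Q(\gamma)\notin K$ if and only if $\gamma\in\calS$, and hence $(\lambda_0,0)\in\calS$. Let $\gamma\in\calS$. The point $E(\gamma)$ is dominated by $K$, and since $Q(\gamma)\notin K$ this must happen through rule 7. Thus $\gamma$ has a successor in $\calS$. Searching repeatedly for such a successor computes an infinite run from the rational points of $K$.

\emph{From a run to a kernel.} Let $\calS$ be the set of configurations of an infinite run. Let $K_0$ consist of $L$, all points of $O$ and $Z_2$, the points $P(\gamma)$ with $\gamma\in\calS$, and the points $Q(\gamma)$ with $\gamma\notin\calS$. No point of $K_0$ dominates a point of $K_0$, because $\calS$ contains $(\lambda_0,0)$ and only legal configurations.

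The set $K_0$ dominates all points of $Z_1$ and $Z_3$, and all points $P(\gamma)$ and $Q(\gamma)$ that it does not contain. It also dominates every $E(\gamma)$, through rule 6 if $\gamma\notin\calS$ and through rule 7 if $\gamma\in\calS$. Therefore $K=V_t\setminus\Dom K_0$ consists of $K_0$ and some points of $P_\lambda,Q_\lambda,E_\lambda$ with a zero coordinate. Hence $\Dom K=\Dom K_0$, and $K$ is a kernel.
\end{proof}

\subsection{Classification of the existence problem}

We begin with the upper bound. The terminology is explained in Appendix~\ref{app:logic}.

\begin{lemma}\label{lem:upper}
The set of rational games that have a stable set is $\Sigma^1_1$.
\end{lemma}
\begin{proof}
For any $K$, the set $\Dom K$ is relatively open in the compact set $\calI(v)$. So every stable set is closed. We code a closed set $K\subseteq\calI(v)$ by a set of rational open boxes whose removal from $\calI(v)$ leaves $K$. By compactness, $K$ misses a finite union of closed rational polyhedra if and only if this is already true after the removal of finitely many of the boxes. For a given finite list of boxes that condition is decidable. Hence disjointness is arithmetical in the code. The same holds for $K\times K$.

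Write $x\succ_\varepsilon y$ if $x(S)\le v(S)$ and $x_i\ge y_i+\varepsilon$ for all $i\in S$, for some nonempty $S$. For rational $\varepsilon$ this relation is a finite union of closed rational polyhedra. We claim that $K$ is stable if and only if the following conditions hold, where $\varepsilon$ and $\delta$ range over the positive rationals:
\begin{enumerate}
\item For every $\varepsilon$, no $x,y\in K$ satisfy $x\succ_\varepsilon y$.
\item For every $\delta$ there is $\varepsilon$ such that, whenever $y\in\calI(v)$ is rational and $y+[-\delta,\delta]^N$ misses $K$, some $x\in K$ satisfies $x\succ_\varepsilon y$.
\end{enumerate}

The first condition says that $K\cap\Dom K=\emptyset$. Suppose that $K$ dominates all other imputations. The imputations at distance at least $\delta$ from $K$ in the maximum norm form a compact set. Each of them has a neighborhood dominated by one point of $K$ with a positive margin, and a finite subcover gives the second condition. Conversely, assume the second condition and let $y\in\calI(v)\setminus K$. Approximate $y$ by rational imputations. A single $\delta$ works for all sufficiently close ones, and a limit point $x\in K$ of their dominators satisfies $x\succ_\varepsilon y$. This proves the claim.

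Both conditions are arithmetical in $v$ and the code, so the existence of a code satisfying them is $\Sigma^1_1$.
\end{proof}

\begin{theorem}\label{thm:main}
There is a positive integer $n$ with the following properties.
\begin{enumerate}
\item The set of rational totally balanced $n$-player games that have a stable set is $\Sigma^1_1$-complete. In particular, it is undecidable.
\item The set of totally balanced $n$-player games that have a stable set is not Borel.
\item Some rational totally balanced $n$-player game has a stable set, but $K\cap\Q^n$ is not hyperarithmetical for any of its stable sets $K$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:sim} to the program of Lemma~\ref{lem:universal} in Appendix~\ref{app:logic}, and then apply Theorem~\ref{thm:rep}. We obtain a continuous family $v_t$ of totally balanced games with a fixed number $n$ of players. For $\xi=0^e1\zeta$, the game $v_{t(\xi)}$ has a stable set if and only if $(e,\zeta)$ has a witness in the sense of Appendix~\ref{app:logic}.

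If $\zeta=0^\infty$, then $t(\xi)=2\cdot3^{-e-1}$, and the game is rational and computable from $e$. The first statement follows from Proposition~\ref{prop:facts}(1) and Lemma~\ref{lem:upper}, since total balancedness is decidable.

For the index $e$ of Proposition~\ref{prop:facts}(2), the mapping $\zeta\mapsto v_{t(0^e1\zeta)}$ is continuous, and the preimage of the set in the second statement is not Borel. Hence that set is not Borel.

Finally, take the index $e$ of Proposition~\ref{prop:facts}(3) and $\zeta=0^\infty$. The resulting game has a stable set. For any stable set $K$, the set $K\cap\Q^n$ computes the rational points of the kernel $\kappa_t^{-1}(K)$, hence an infinite run, and hence a witness. It therefore cannot be hyperarithmetical.
\end{proof}

\begin{table}[ht]
\centering
\begin{tabular}{l|ll}
Property of the game & Rational games & All games\\\hline
The core is nonempty & decidable & polyhedral cone\\
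The core is a stable set & decidable & semialgebraic set\\
A stable set exists & $\Sigma^1_1$-complete & non-Borel set
\end{tabular}
\caption{Three properties of $n$-player games, with $n$ as in Theorem~\ref{thm:main}. The first two rows follow from linear programming and from quantifier elimination over the reals.}
\label{tab}
\end{table}

\subsection{Relation to other constructions}\label{sub:relation}

\begin{description}
\item[The example of Lucas] The game of \cite{Lucas69} already uses complementary pairs of players to confine stable sets to a cube. It also uses faces on which a player cannot gain, and a cycle of length three that prevents existence. These three devices are his. The additions here are inequalities with arbitrary coefficients and the second round of localization, which together make the remaining domination relation programmable.
\item[Arbitrary closed components] Shapley \cite{Shapley59} showed that an arbitrary closed set of a suitable dimension occurs as a component of \emph{some} stable set. A reduction to the existence problem requires control of \emph{all} stable sets, which Theorem~\ref{thm:rep} provides.
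\item[Kernels and infinite runs] The existence of a kernel in a computable countable digraph is $\Sigma^1_1$-complete \cite{BGW}. The use of two-cycles as Boolean variables and of an odd cycle as a contradiction is standard in that setting. The logical strength of programs that guess natural numbers is also classical; see \cite{AP}. Proposition~\ref{prop:sim} realizes these ideas with finitely many linear inequalities.
\end{description}

\section{Examples}\label{sec:ex}

We apply Theorem~\ref{thm:rep} to two simple kinds of digraphs.

\subsection{Finite digraphs}

Take the vertices of a finite loopless digraph as states, and replace each arc by a rule that always holds. In any kernel, each cube lies entirely inside or entirely outside. The stable sets of the resulting game thus correspond to the kernels of the finite digraph. A directed triangle gives another totally balanced game without a stable set. The complete digraph on $s$ vertices, with arcs in both directions, gives a totally balanced game with exactly $s$ stable sets, for every $s\ge1$.

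\subsection{A geometric progression}

Let $k=1$ and take two states that dominate each other under the condition $p/2<q<p$. The induction in the proof of Proposition~\ref{prop:sim} shows that the kernel is unique and equals
\[
\{0\}\cup\{2^{-\nu}\mid\nu\in\N\}
\]
in each state. We obtain a rational game with a unique stable set, which meets a line segment in a countably infinite set. This stable set is not semialgebraic. In particular, it is not a finite union of polytopes.

\section{Conclusions}\label{sec:concl}

We have shown that the existence of a stable set is undecidable and have determined its exact degree. The main tool is Theorem~\ref{thm:rep}, which uses localized core constraints to turn a polyhedral digraph into a game without creating or losing kernels. The following questions are not answered by our proof.
\begin{enumerate}
\item How small can $n$ be in Theorem~\ref{thm:main}? The construction gives a very large number, which we have not computed.
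\item Is existence decidable for constant-sum games? Our argument starts from a nonempty core, so it does not apply to essential constant-sum games.
\item Is existence decidable for the games defined by edge weights of a graph, which are the running example of \cite{DP}? Theorem~\ref{thm:main} covers their hypergraph games of rank $n$, since by M\"obius inversion every $n$-player game is of that form.
\item Our games lie on the boundary of the cone of games with a nonempty core. Is there an open set of games without a stable set?
\end{enumerate}

\appendix
\section*{Appendix}

\section{Notions from Computability Theory}\label{app:logic}

A set of natural numbers, or of finite objects coded by them, is $\Sigma^1_1$ if it is defined by an existential quantifier over $\N^\N$ followed by an arithmetical formula. It is \emph{$\Sigma^1_1$-complete} if, in addition, every $\Sigma^1_1$ set is its preimage under a computable mapping. Neither such a set nor its complement is computably enumerable. A set is \emph{hyperarithmetical} if both it and its complement are $\Sigma^1_1$. Anything computable from a hyperarithmetical set is hyperarithmetical. We refer to \cite{Rogers} for these facts.

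Fix an effective enumeration of Turing machines that run on empty input with two oracles $\zeta\in\{0,1\}^\N$ and $f\in\N^\N$. We call $f$ a \emph{witness} for $(e,\zeta)$ if machine $e$ does not halt with these oracles.

\begin{proposition}\label{prop:facts}
The following statements hold.
\begin{enumerate}
\item The set of $e$ for which $(e,0^\infty)$ has a witness is $\Sigma^1_1$-complete.
\item For some $e$, the set of $\zeta$ for which $(e,\zeta)$ has a witness is not Borel.
\item For some $e$, the pair $(e,0^\infty)$ has a witness but no hyperarithmetical witness.
\end{enumerate}
\end{proposition}
\begin{proof}
The first statement follows from Kleene's normal form for $\Sigma^1_1$ sets \cite[Chapter~16]{Rogers}. For the second, regard $\zeta$ as a set of finite sequences of natural numbers, and let the machine halt when it finds an initial segment of $f$ outside that set. If $\zeta$ is a tree, the witnesses are its infinite branches. The trees with an infinite branch form a non-Borel set \cite[Theorem~27.1]{Kechris}. For the third, apply the same test to a computable tree that has infinite branches but no hyperarithmetical one. Such a tree exists by a theorem of Kleene \cite[Chapter~16]{Rogers}.
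\end{proof}

\begin{lemma}\label{lem:universal}
There is a program which, for every oracle $\xi=0^e1\zeta$, has an infinite run if and only if $(e,\zeta)$ has a witness. A witness is computable from any infinite run.
\end{lemma}
\begin{proof}
The conditions \eqref{eq:trans} provide increments, decrements and zero tests, which suffice to simulate Turing machines \cite{Minsky}. To read an oracle bit, place its position in the first counter and allow transitions to two labels with opposite tests. Exactly one of the two successors is legal.

The program first finds $e$ and sets $\sigma$ to the empty sequence. In each subsequent round it guesses a number, appends it to $\sigma$, and simulates $|\sigma|$ steps of machine $e$ with the oracles $\zeta$ and $\sigma$. A query beyond the end of $\sigma$ ends the simulation without halting. If the machine halts, the program moves to a label without transitions. Otherwise it starts the next round.

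Every round is finite, so an infinite run guesses a whole sequence $f$. This sequence is a witness, since a halting computation would be detected in some round. Conversely, guessing the values of a witness gives an infinite run.
\end{proof}

\section{Proof of Theorem \ref{thm:rep}}\label{app:proof}

We construct a cube system and an injective mapping $j\colon V\to B$ such that $K\mapsto j^{-1}(K)$ is a bijection between kernels. Multiplying all $\varphi_r$ and $\psi_r$ by a small positive rational, we may assume that their components are bounded by $1/(5m)$ in absolute value on $[0,1]^k$. Put $\Lambda=3(m+1)/4\ge3/2$.

\paragraph{Coordinates.}
The cube $B$ has the following coordinates:
\begin{itemize}
\item $k$ \emph{data} coordinates, whose values at $x$ form a vector $p(x)$;
\item for each rule $r$, a set $R_r=\{(r,0),\dots,(r,m)\}$ of \emph{registers};
\item for each state $a$, a set $F_a$ of three \emph{flags};
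\item for each flag $f$, a \emph{partner} $f^*$.
\end{itemize}
A set of coordinates is \emph{admissible} if the flags and partners in it all lie in a single set $F_a$, or all lie in a single set $\{f,f^*\}$. Subsets of admissible sets are admissible. A point is admissible if its support is.

The point $x=j(a,p)$ has data $p$. Its flags in $F_a$ equal $1$, and all other flags and all partners equal $0$. Its registers are
\begin{align*}
x_{r,0}&=\tfrac34+\sum_{i=1}^m\varphi_{r,i}(p), & x_{r,i}&=\tfrac34-\varphi_{r,i}(p) &&\text{if }a=a(r),\\
x_{r,0}&=1, & x_{r,i}&=\tfrac34-\psi_{r,i}(p) &&\text{if }a=b(r),
\end{align*}
where $i=1,\dots,m$. The registers of all other rules equal $0$. This is unambiguous because $a(r)\ne b(r)$. The mapping $j$ is injective, and its values are admissible points of $B$. If $a=a(r)$, then
\begin{equation}\label{eq:source}
x(R_r)=\Lambda\qquad\text{and}\qquad x_{r,0}<1.
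\end{equation}

Let $\calG_a$ be the set of affine functions $x\mapsto\pm\bigl(x_u-j(a,p(x))_u\bigr)$, where $u$ ranges over all registers. For a rule $r$, a flag $f\in F_{a(r)}$ and a function $g\in\calG_{a(r)}\cup\{0,\,1-x_f\}$, consider the \emph{test inequality}
\begin{equation}\label{eq:test}
x(R_r)-\tfrac14x_f+\theta g(x)\le\Lambda-\tfrac14.
\end{equation}
Here $\theta>0$ is a rational number so small that all coefficients and constant terms of the functions $\theta g$ are at most $1/10$ in absolute value. Write \eqref{eq:test} as $\ell\cdot x\le\beta$. Then $\supp\ell$ contains only data coordinates, registers and $f$, and
\begin{equation}\label{eq:slack}
\max_i\ell_i\le\tfrac{11}{10}<\tfrac{23}{20}\le\beta.
\end{equation}
By \eqref{eq:source}, every point $j(a(r),p)$ satisfies \eqref{eq:test} with equality.

\paragraph{The cube system.}
The system consists of three types of inequalities.
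\begin{enumerate}
\item[(I)] For each inadmissible set $J$ of coordinates, the inequality $x(J)\le1$.
\item[(II)] For each test inequality $\ell\cdot x\le\beta$, with rule $r$ and flag $f$, and each nonempty $J\subseteq\supp\ell$, the inequality
\[
\ell_J\cdot x+x\bigl(F_{a(r)}\setminus\{f\}\bigr)-x_{f^*}\le\beta_J.
\]
\item[(III)] For each rule $r$, the inequality
\[
x(R_r)-\tfrac1{12}\,x(F_{a(r)})+x(F_{b(r)})\le\Lambda-\tfrac14.
\]
\end{enumerate}
All of them hold on $\Delta$. Those of types (II) and (III) hold strictly there, by \eqref{eq:marginal}, \eqref{eq:slack} and $\Lambda-\frac14>1$.

\paragraph{First reduction.}
No point of $\Delta$ is dominated, and points of $\Delta$ dominate only through type (I). A point dominated through type (I) is inadmissible and lies outside $\Delta$. Conversely, let $y\notin\Delta$ be inadmissible and put $J=\supp y$. Then $y/y(J)\in\Delta$ dominates $y$ through $x(J)\le1$. By Lemma~\ref{lem:reduce}(1), $B$ has the same kernels as
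\[
Y_1=B\setminus\Dom\Delta=\Delta\cup\{x\in B\mid x\text{ is admissible}\}.
\]
Suppose that $x\succ y$ with $x,y\in Y_1$. Then $y\notin\Delta$, so $y$ is admissible and the domination is of type (II) or (III). It follows that $x\notin\Delta$, so $x$ is admissible too.

\paragraph{Second reduction.}
Let $H$ be the set of admissible points with a positive partner coordinate. A point of $H$ has at most one positive flag, whereas a point dominated through type (II) or (III) has at least two. Hence no point of $H$ is dominated within $Y_1$. By Lemma~\ref{lem:reduce}(1), $Y_1$ has the same kernels as
\[
Y_2=Y_1\setminus\Dom H.
\]
A point of $Y_1$ that dominates through type (II) belongs to $H$. So all domination within $Y_2$ is of type (III).

\begin{lemma}\label{lem:three}
The following statements hold.
\begin{enumerate}
\item $j(V)\subseteq Y_2$.
\item If $x,y\in Y_2$ and $x\succ y$, then $x\in j(V)$.
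\item $j(a,p)\succ j(b,q)$ if and only if $(a,p)\succ(b,q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first statement, suppose that $x\in H$ dominates $y=j(a,p)$. Type (III) would require three positive flags of $x$. So the domination is of type (II), for some test inequality $\ell\cdot x\le\beta$ with rule $r$ and flag $f$, and some set $J$. Two flags of $F_{a(r)}$ are positive at $y$, which gives $a=a(r)$. Since $x$ is admissible and $x_{f^*}>0$, we have $x(F_a\setminus\{f\})=0$. Now \eqref{eq:dom} yields
\[
\ell_J\cdot y>\ell_J\cdot x\ge\beta_J+x_{f^*}>\beta_J.
\]
This contradicts Lemma~\ref{lem:local}(1), because $y$ satisfies the test inequality.

For the second statement, let $x$ dominate $y$ through the inequality (III) of a rule $r$, and put $a=a(r)$. The point $x$ is admissible and its three flags in $F_a$ are positive. All its other flags and all its partners therefore vanish, and \eqref{eq:dom} gives
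\begin{equation}\label{eq:effective}
x(R_r)-\tfrac1{12}\,x(F_a)\ge\Lambda-\tfrac14.
\end{equation}

We claim that $x$ satisfies every test inequality of the rule $r$. Suppose that $\ell\cdot x>\beta$ for one of them, with flag $f$. By Lemma~\ref{lem:local}(2), there are a nonempty set $J\subseteq\supp\ell$ and a point $z\in B$ with $\ell_J\cdot z>\beta_J$ and $\ell_i(x_i-z_i)>0$ for all $i\in J$. Keep the coordinates of $z$ in $J$, choose $z_{f^*}\in(0,1]$ with $z_{f^*}\le\ell_J\cdot z-\beta_J$, and set all other coordinates of $z$ to $0$. Then $z\in H$. We have $z_{f^*}>0=x_{f^*}$, and $z_{f'}=0<x_{f'}$ for $f'\in F_a\setminus\{f\}$. Hence $z$ dominates $x$ through the corresponding inequality (II). This contradicts $x\in Y_2$ and proves the claim.

The three test inequalities with $g=0$ read
\[
x(R_r)-\tfrac14x_f\le\Lambda-\tfrac14,\qquad f\in F_a.
\]
Their average is the reverse of \eqref{eq:effective}, so all three are equalities. The remaining test inequalities now give $1-x_f\le0$ for all $f\in F_a$ and $g(x)\le0$ for all $g\in\calG_a$. Since $\calG_a$ is closed under a change of sign, we conclude that $x=j(a,p(x))$.

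For the third statement, only type (III) needs to be considered, by the first statement. In the inequality of a rule $r$, the conditions of \eqref{eq:dom} on the flags hold exactly when $a=a(r)$ and $b=b(r)$. In that case \eqref{eq:source} shows that $j(a,p)$ satisfies the inequality with equality, and that the condition on the register $(r,0)$ holds. The condition on the register $(r,i)$, $i\ge1$, is $\frac34-\varphi_{r,i}(p)<\frac34-\psi_{r,i}(q)$. This is the $i$-th inequality of the rule $r$.
\end{proof}

The kernels of $B$ are those of $Y_2$. By Lemma~\ref{lem:three} and Lemma~\ref{lem:reduce}(2), the mapping $K\mapsto j^{-1}(K)$ is a bijection from these kernels onto the kernels of $V$. Proposition~\ref{prop:game} now gives the first part of the theorem, with $\kappa=\iota\circ j$.

For a family $V_t$, the constant terms are bounded on $[0,1]$, so the initial scaling and $\theta$ can be chosen independently of $t$. The left-hand sides in (I)--(III) then do not depend on $t$, while the right-hand sides and the constant terms of $j$ are affine in $t$ with rational coefficients. The second part follows from the last two sentences of Proposition~\ref{prop:game}.\qed

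\end{document}
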